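\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\newcommand{\Tb}{\mathbb T}
\newcommand{\Nc}{\mathcal N}\newcommand{\Kc}{\mathcal K}\newcommand{\Dc}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Non-Central Limit Theorems for Nodal Domains and Excursion Components of Arithmetic Random Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
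We study the number of connected components of the excursion sets of Arithmetic Random Waves on the two-torus, including the number of nodal domains. Let $4\pi^2n$ be the eigenvalue and $\Nc_n$ its multiplicity. For a density one sequence of energies and every level, once the second Wiener chaos is removed the count has variance $O(n^2/\Nc_n^2)$, and at that scale it converges to a weighted sum of independent centred chi-square variables. At non-zero levels it suffices to remove the random norm, and we obtain the partial correlation structure of these counts. For nodal domains nothing has to be removed when the lattice points are very evenly spread, as happens for infinitely many powers of $5$; for generic $n$ the full variance is $O(n^2\Nc_n^{-5/3+\eps})$. For each $u\ne0$ the limit law is non-degenerate at one at least of the levels $\pm u$. Non-degeneracy at level zero is left open.
\end{abstract}

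\section{Introduction}

The local geometry of Arithmetic Random Waves is now well understood. The relative fluctuations of the nodal length have order $1/\Nc_n$ \cite{KKW}; they come from the fourth Wiener chaos and are not Gaussian \cite{MPRW}. At non-zero levels, the boundary length and the Euler characteristic follow the $L^2$ norm of the wave, at the larger scale $\Nc_n^{-1/2}$ \cite{CMR}. Cammarota, Maffucci, Marinucci and Rossi \cite{CMMR} examined what remains when the norm is regressed out. They computed the resulting partial correlations for lengths and nodal intersections, found \emph{resonant pairs} of levels, and proposed to investigate other geometric functionals.

Far less is known about the number of nodal domains, or of excursion components. These functionals are not local, and no Kac--Rice formula applies to them. Nazarov and Sodin \cite{NS09,NS16} found the asymptotics of the mean; for the torus see \cite{Bou,KW,Roz}. Rozenshein's concentration theorem \cite{Roz} bounds the relative fluctuations by a small negative power of $\Nc_n$. For spherical and planar waves there are variance bounds \cite{NS20,BMM22,BMM25}. Limit theorems are known for fields whose covariance decays fast enough \cite{BMM24,McA}, and for the discrete Gaussian free field, where McAuley and Muirhead \cite{MM} applied the chaos expansion to cluster counts. The covariance of a toral eigenfunction is periodic, and these results do not cover it.

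In this paper we carry the theory of \cite{KKW,MPRW,CMMR} over to component counts, down to the scale $1/\Nc_n$. There are two ingredients. The first is an inequality for the spatial average of an arbitrary functional of range $r$ wavelengths: its chaoses of order at least four are smaller than the functional by a factor $r/\Nc_n$. It rests on the four-point argument of Zygmund \cite{Zyg}. The trivial bound $1/r$ for the density of components of diameter $r$ just fails to make these contributions summable over scales. The second ingredient is a power saving over that bound, valid also at the nodal level, which is expected to be critical for percolation \cite{BS}. Its proof combines the unstable cells and Gaussian isoperimetry of \cite{NS09} with a gluing construction in the spirit of Russo--Seymour--Welsh theory. It uses no positive association.

\section{Background and notation}

\subsection{Arithmetic random waves}

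Let $S$ be the set of sums of two squares. For $n\in S$ put $\Lambda_n=\{\lambda\in\Z^2:|\lambda|^2=n\}$, $\Nc=\Nc_n=|\Lambda_n|=n^{o(1)}$ and $E_n=4\pi^2n$. The Arithmetic Random Wave is
\[T_n(x)=\Nc^{-1/2}\sum_{\lambda\in\Lambda_n}a_\lambda e^{2\pi i\langle\lambda,x\rangle},\qquad x\in\Tb^2=\R^2/\Z^2,\]
where the $a_\lambda$ are standard complex Gaussians, independent except that $a_{-\lambda}=\overline{a_\lambda}$. The set $\Lambda_n^+$ contains one point of each pair $\pm\lambda$.

Let $\theta_\lambda$ be the argument of $\lambda$, let $\mu_n=\Nc^{-1}\sum_\lambda\delta_{\theta_\lambda}$, and let $\sigma$ be the uniform probability measure on the circle. We write $\widehat\mu(m)=\int e^{-im\theta}d\mu$ and
\[\delta_n=\sup_{I\text{ arc}}|\mu_n(I)-\sigma(I)|,\qquad d_n(M)^2=\sum_{k=1}^M|\widehat\mu_n(2k)|^2 .\]
Parseval's identity for the distribution function of $\mu_n-\sigma$ gives $d_n(M)\le CM\delta_n$. A probability measure $\mu$ on the circle is \emph{$R$-regular} if it is invariant under rotation by $\pi/2$ and $\frac12\sigma(I)\le\mu(I)\le2\sigma(I)$ for all arcs $I$ of length at least $1/R$.

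A non-zero vector is the sum of at most two ordered pairs of points of $\Lambda_n$, because two distinct circles meet at most twice. The number $S_6(n)$ of sextuples in $\Lambda_n$ with sum zero is $O(\Nc^{7/2})$ \cite{BB}. (The sharp bound $O(\Nc^3)$ is proved in \cite{XZ}; we do not need it.)

\subsection{Geometry of level sets}

For $u\in\R$ let $\Kc_n^u$ be the number of connected components of $\{T_n>u\}$, and let $\Dc_n$ be the number of nodal domains. If $2^a$ exactly divides $n$, every $\lambda\in\Lambda_n$ is $(1+i)^a$ times a Gaussian integer with odd coordinate sum. Hence $-T_n$ is a translate of $T_n$, and $\Dc_n=2\Kc_n^0$.

For a probability measure $\mu$ on the circle invariant under rotation by $\pi/2$, let $f$ be the centred stationary Gaussian field on $\R^2$ with spectral measure $\mu$. For $\mu=\mu_n$ this is $f(y)=T_n(y/\sqrt{E_n})$, and for $\mu=\sigma$ it is Berry's random wave. The level $u$ is fixed throughout, and a \emph{level curve} is a component of $\{f=u\}$ in $\R^2$. Constants may depend on $u$ and on auxiliary exponents, but never on $\mu$ or $n$.

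\subsection{Chaos expansion}

We write $F[q]$ for the projection of a square-integrable functional $F$ on the $q$-th Wiener chaos, $F[\ge q]=\sum_{j\ge q}F[j]$, and $\|F\|$ for its $L^2(\P)$ norm. If $F$ is invariant under translations of $T_n$, it is even in $T_n$, so its odd projections vanish. Put $\zeta_\lambda=|a_\lambda|^2-1$ and
\[W_k=W_k(n)=\sqrt{2/\Nc}\sum_{\lambda\in\Lambda_n^+}\zeta_\lambda e^{-2ik\theta_\lambda},\quad k\ge0;\qquad\text{thus}\quad\int_{\Tb^2}T_n^2-1=\sqrt{2/\Nc}\,W_0 .\]
If $\mu_n\Rightarrow\sigma$, the central limit theorem shows that the $W_k$ converge jointly, with all moments, to independent standard Gaussians $Z_k$. Here $Z_0$ is real and the others are complex. For real sequences $\kappa,\kappa'\in\ell^2$ set
\[Q(\kappa)=\sum_{k\ge0}\kappa_k(|Z_k|^2-1),\qquad\langle\kappa,\kappa'\rangle=\E[Q(\kappa)Q(\kappa')]=2\kappa_0\kappa_0'+\sum_{k\ge1}\kappa_k\kappa_k',\]
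and $|\kappa|^2=\langle\kappa,\kappa\rangle$. If $\kappa\neq0$, the law of $Q(\kappa)$ is not Gaussian. We write $Y_n\simeq Q(\kappa)$ when $\mu_n\Rightarrow\sigma$ and
\[\lim_{K\to\infty}\limsup_{n}\Big\|Y_n-\sum_{k\le K}\kappa_k(|W_k(n)|^2-1)\Big\|=0 .\]
This implies convergence in law to $Q(\kappa)$, jointly with the $W_k$ and with any other sequences of this kind, and convergence of variances and covariances. For instance, by \cite{MPRW} the centred nodal length $\mathcal L_n$, multiplied by a positive normalizing factor, is $\simeq Q((0,-1,0,0,\dots))$.

\section{Main results}

The results involve a number $\gamma(u)$ and a sequence $\kappa(u)\in\ell^2$ which depend only on $u$. They are defined in \eqref{eq:def}, as limits of the gradient and the Hessian at $\mu=\sigma$ of truncated Nazarov--Sodin constants.

\subsection{The number of nodal domains}

We use two conditions on a sequence of energies with $\Nc_n\to\infty$:
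\begin{itemize}
\item[(A)] $\mu_n\Rightarrow\sigma$, and $\mu_n$ is $\Nc^{9/10}$-regular;
\item[(B)] $\sum_{1\le k\le\Nc^{7/9}}k^{-1/4}|\widehat\mu_n(2k)|^2=o(1/\Nc)$.
\end{itemize}

\begin{proposition}\label{prop:arith}
{\rm(i)} There is a set $S'\subset S$ of relative density one along which $\Nc\to\infty$, condition {\rm(A)} holds, $\delta_n\le\Nc^{-3/5}$, and $d_n(M)^2\le M\Nc^{-1+o(1)}$ uniformly for $M\le\Nc$.

{\rm(ii)} For each prime $p\equiv1\pmod4$, both {\rm(A)} and {\rm(B)} hold along an infinite sequence of powers of $p$.
\end{proposition}

\begin{theorem}\label{thm:nodal}
We have $\gamma(0)=\kappa_0(0)=0$, and the following statements hold.

{\rm(i)} Under {\rm(A)}, in particular along $S'$,
\[\frac{\Nc_n}{4E_n}\big(\Dc_n-\E\Dc_n-\Dc_n[2]\big)\simeq Q(\kappa(0)).\]

{\rm(ii)} Under {\rm(A)} and {\rm(B)},
\[\frac{\Nc_n}{4E_n}\big(\Dc_n-\E\Dc_n\big)\simeq Q(\kappa(0)),\qquad\Var(\Dc_n)=\big(16|\kappa(0)|^2+o(1)\big)\frac{E_n^2}{\Nc_n^2}.\]

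{\rm(iii)} Along $S'$ we have $\Var(\Dc_n)=O(n^2\Nc_n^{-5/3+\eps})$ for every $\eps>0$.
\end{theorem}

\subsection{Non-zero levels and the partial correlation structure}

Let $\phi$ be the standard Gaussian density.

\begin{theorem}\label{thm:level}
Let $u\ne0$. Suppose that $\Nc_n\to\infty$ and $\delta_n\le\Nc_n^{-1/2-\eps}$ for some $\eps>0$, as is the case along $S'$. Then
\begin{equation}\label{eq:main}
\frac{\Nc_n}{2}\left(\frac{\Kc_n^u-\E\Kc_n^u}{E_n}-\gamma(u)\Big(\int_{\Tb^2}T_n^2-1\Big)\right)\simeq Q(\kappa(u)).
\end{equation}
Moreover
\begin{equation}\label{eq:odd}
\kappa_1(u)-\kappa_1(-u)=-\frac{u\phi(u)}{8\pi},
\end{equation}
so the limit is non-degenerate and non-Gaussian at one at least of the levels $u$, $-u$.
\end{theorem}

As in \cite{CMMR}, the partial correlation $\Corr^*$ is the correlation between the residuals of the linear regressions on $\int T_n^2$.

\begin{corollary}\label{cor:corr}
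Along the sequences of Theorem \ref{thm:level}, for non-zero levels with $\kappa(u_1),\kappa(u_2)\ne0$,
\[\Corr^*(\Kc_n^{u_1},\Kc_n^{u_2})\to\frac{\langle\kappa(u_1),\kappa(u_2)\rangle}{|\kappa(u_1)|\,|\kappa(u_2)|},\qquad\Corr^*(\Kc_n^{u_1},\mathcal L_n)\to-\frac{\kappa_1(u_1)}{|\kappa(u_1)|}.\]
Under {\rm(A)} and {\rm(B)} the same holds with the level zero allowed.
\end{corollary}

\subsection{Large level curves}

Let $X(y,r)$ be the number of level curves that meet both the closed disc $\bar B(y,r)$ and the circle $\partial B(y,100r)$. The trivial bound for its size is $O(r)$. Put $\alpha_0=5/6$, and $\alpha_u=0$ for $u\ne0$.

\begin{theorem}\label{thm:cross}
If $R\ge1$ and $\mu$ is $R$-regular, then $\|X(0,R)\|\le C_\eps R^{\alpha_u+\eps}$ for every $\eps>0$.
\end{theorem}

This applies to Berry's wave for all $R$. For that field, decay of crossing probabilities at non-zero levels is proved in \cite{MRV}; what we need is a moment bound that is uniform in $\mu$.

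\subsection{Discussion}

\begin{remark}
By Corollary \ref{cor:corr}, two levels are resonant exactly when their vectors $\kappa$ are positively proportional. For the boundary length, the fourth chaos written in \cite{CMMR} corresponds to a multiple of $(2u^4-8u^2,-1,0,0,\dots)$. Proportionality is then a single equation, which is the algebraic curve found there. For component counts all coordinates have to be compared.
\end{remark}

\begin{remark}
Two points are not settled. First, we do not prove that $\kappa(0)\ne0$; if it vanishes, Theorem \ref{thm:nodal}(ii) says that the variance is $o(n^2/\Nc_n^2)$. Second, condition (B) is restrictive, and we do not prove that $\Dc_n[2]$ is negligible for generic $n$. By Proposition \ref{prop:master}, this would follow from Theorem \ref{thm:cross} with any $\alpha_0<1/2$. The percolation model of \cite{BS} suggests $\alpha_0=0$.
\end{remark}

\subsection{Plan of the paper}

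Section \ref{sec:cross} proves Theorem \ref{thm:cross}. Section \ref{sec:chaos} studies the chaos expansion of spatial averages, and Section \ref{sec:proofs} applies it to component counts. Appendix \ref{app} contains the local estimates and the proof of Proposition \ref{prop:arith}.

\section{Large Level Curves}\label{sec:cross}

A \emph{cell} is a closed unit square of the lattice $\Z^2$, and $3q$ is the block of nine cells centred at the cell $q$. A point is \emph{$\beta$-critical} for a function $g$ if $|g-u|\le\beta$ and $|\nabla g|\le\beta$ there. Let $L_q$ be the number of level curves meeting $q$. The following estimates are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:local}
{\rm(i)} For $0<\beta\le\frac12$, a given cell contains a $\beta$-critical point of $f$ with probability at most $C\beta\log(1/\beta)$. In particular $u$ is almost surely a regular value.

{\rm(ii)} $\P(L_q>s)\le Ce^{-c\sqrt s}$.

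{\rm(iii)} Let $\mu$ be $r$-regular, $r\ge10$, and let $h$ have Cameron--Martin norm at most $t$. Summing over the cells that meet a disc of radius $5r$, we have
$\sum_q\sup_q|h|^2\le Crt^2$ and $\sum_q\sup_q|h|^6\le Ct^6$.
\end{lemma}

The next lemma turns an unlikely event with many long curves into a very likely event with one path that meets few curves.

\begin{lemma}\label{lem:cheap}
Let $R$ be large, $\mu$ be $R$-regular, $10\le r\le R$ and $k\ge1$. Let $a\in\R^2$ and let $D,D'$ be discs. Suppose that, with probability at least $R^{-10}$, there are $k$ distinct level curves each containing an arc from $D$ to $D'$ inside $\bar B(a,4r)$. Then, with probability at least $1-R^{-10}$, some path in $B(a,5r)$ joins the closed $1$-neighbourhoods of $D$ and $D'$ and meets at most
\[C(\log R)^7r^{5/3}/k\]
level curves. If $u\ne0$, this bound may be replaced by $C(\log R)^6$.
\end{lemma}

\begin{proof}
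Let $\mathcal E$ be the event in the hypothesis, $\beta=r^{-1/3}$ and $L=(\log R)^3$. We consider only cells meeting $B(a,5r)$. Let $\mathcal G$ be the event that all of them have $L_q\le L$, and $\mathcal S$ the event that at most $Cr^2\beta\log(1/\beta)$ of them contain a $\beta$-critical point. By Lemma \ref{lem:local} and Markov's inequality, $\P(\mathcal G^c)\le R^{-11}$ and $\P(\mathcal S)\ge1/2$.

The Gaussian isoperimetric inequality \cite{Bor} shows that if an event has probability at least $R^{-11}$, then its enlargement by the Cameron--Martin ball of radius $t=C\sqrt{\log R}$ has probability at least $1-R^{-11}$. So with probability at least $1-R^{-10}$ we have $f\in\mathcal G$ and
\[f=f_0+h_0=f_1+h_1,\qquad f_0\in\mathcal S,\quad f_1\in\mathcal E\cap\mathcal G,\]
where $h_0,h_1$ have norm at most $t$.

Call a cell $q$ meeting $\bar B(a,4r)$ \emph{bad} if $3q$ contains a $\beta$-critical point of $f_0$, or a point with $|h_0|+|h_1|>\beta/4$. By Lemma \ref{lem:local}(iii), the number of bad cells is
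\[B\le Cr^2\beta\log(1/\beta)+Crt^2\beta^{-2}\le Cr^{5/3}\log R .\]
Each cell meets at most $L$ level curves of $f_1$. Hence one of the $k$ arcs of $\{f_1=u\}$, say $\Gamma$, meets at most $LB/k$ bad cells.

Let $\Phi$ be the time-one flow of the vector field $\nabla f_0/\max(|\nabla f_0|,\beta)$. It is continuous, it moves points by at most $1$, and $f_0$ does not decrease along it. Suppose that $y\in\Gamma$ lies in a cell which is not bad. Then $|f_0(y)-u|\le\beta/4$, and along the trajectory of $y$ the function $f_0$ grows at rate at least $\beta$ as long as $f_0\le u+\beta$. Thus $f_0(\Phi(y))\ge u+3\beta/4$, and so $f(\Phi(y))>u$. It follows that the path $\Phi(\Gamma)$ meets $\{f=u\}$ only inside the blocks $3q$ of the bad cells visited by $\Gamma$. It therefore meets at most $9L^2B/k$ level curves of $f$.

Now let $u\ne0$. Since $f$ and $-f$ have the same law, with probability at least $1-R^{-10}$ we have $f\in\mathcal G$ and $f=-f_1+h$, with $f_1\in\mathcal E$ and $h$ of norm at most $t$. On one of the arcs of $\{f_1=u\}$ we have $f=h-u$. This arc meets $\{f=u\}$ only in cells where $\sup|h|\ge2|u|$. By Lemma \ref{lem:local}(iii) there are at most $Ct^6$ such cells, so the arc meets at most $Ct^6L$ level curves.
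\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cross}]
Fix a small $\eta\le10^{-3}$. By Lemma \ref{lem:local}(ii) we may assume that $R$ is large in terms of $\eta$. Let $x(r,p)$ be the least integer $x\ge0$ with $\P(X(0,r)>x)\le p$. We claim that, for $10/\eta\le r\le R$ and $p\ge R^{-9}$,
\begin{equation}\label{eq:rec}
x(r,p)\le160\,x(2\eta r,p/320)+C_\eta(\log R)^6r^{\alpha_u}.
\end{equation}

Let $x=x(r,p)\ge1$, so that $\P(X(0,r)\ge x)>p$. Each curve counted by $X(0,r)$ contains an arc in $\bar B(0,2r)$ from $\bar B(0,r)$ to $\partial B(0,2r)$. Take an $\eta r$-net of $\bar B(0,2r)$ with $O(\eta^{-2})$ points. By the pigeonhole principle there are net points $a,b$, with $r/2\le|b-a|\le4r$, such that the hypothesis of Lemma \ref{lem:cheap} holds with
\[D=\bar B(a,\eta r),\qquad D'=\bar B(b,\eta r),\qquad k=\lceil c\eta^4x\rceil;\]
indeed the probability in question is at least $c\eta^4p\ge R^{-10}$. The same holds for all translates of this configuration and their rotations by multiples of $\pi/2$. Let $H$ be the bound given by the lemma.

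Put $v=b-a$ and $m=\lceil10r/|v|\rceil\le20$. Consider the square centred at $0$, with one side parallel to $v$ and side length $2m|v|$. Divide its boundary into $8m\le160$ segments $[z_j,z_{j+1}]$ of length $|v|$. Outside an event of probability $160R^{-10}\le p/2$, the lemma gives for each $j$ a path in $B(z_j,5r)$ from $\bar B(z_j,2\eta r)$ to $\bar B(z_{j+1},2\eta r)$ that meets at most $H$ level curves. Join consecutive paths inside these small discs. Since $10r\le|z_j|\le20r$, we obtain a closed curve in $\{5r\le|y|\le25r\}$ which is homotopic there to the boundary of the square.

Every level curve counted by $X(0,r)$ meets this closed curve. So it either meets one of the paths, or it meets a disc $\bar B(z_j,2\eta r)$. In the second case it is counted by $X(z_j,2\eta r)$, because its diameter is at least $99r$. Hence
\[X(0,r)\le160H+\sum_jX(z_j,2\eta r),\]
and a union bound gives $x\le160\,x(2\eta r,p/320)+160H$. For $u\ne0$ this is \eqref{eq:rec}. For $u=0$ it has the form $x\le A+A'/x$ with $A'=C_\eta(\log R)^7r^{5/3}$. This implies $x\le A+\sqrt{A'}$, and \eqref{eq:rec} follows again.

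Iterate \eqref{eq:rec} from $(r,p)=(R,R^{-8})$ until $r<10/\eta$. This takes $J\le\log R/\log(1/2\eta)$ steps, so $320^J\le R$ and $p$ stays above $R^{-9}$. At the last scale, $x(r,p)\le C_\eta(\log R)^3$ by Lemma \ref{lem:local}(ii). For $\eta$ small we have $160(2\eta)^{5/6}\le1/2$ and $160^J\le R^{\eps/2}$. Therefore $x(R,R^{-8})\le C_\eps R^{\alpha_u+\eps}$. Finally, Lemma \ref{lem:local}(ii) gives $\E X(0,R)^4\le CR^8$, so the exceptional event contributes $O(1)$ to $\|X(0,R)\|$.
\end{proof}

\section{The Chaos Expansion of Spatial Averages}\label{sec:chaos}

In polar coordinates,
\[f(se^{i\vartheta})=\sum_{m\in\Z}\xi_mJ_m(s)e^{im\vartheta},\qquad\xi_{-m}=(-1)^m\overline{\xi_m},\qquad\E[\xi_m\overline{\xi_{m'}}]=i^{m-m'}\widehat\mu(m-m').\]
For $\mu=\mu_n$ we have $\xi_m=i^m\Nc^{-1/2}\sum_\lambda a_\lambda e^{-im\theta_\lambda}$. The vector $\xi^M=(\xi_m)_{|m|\le M}$ lies in a real Euclidean space of dimension $2M+1$, and it is standard Gaussian when $\mu=\sigma$.

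In this section $F$ is a bounded Borel function of $\xi^M$ which is invariant under rotations of the plane. We write $\|F\|_\mu$ for its $L^2$ norm when the spectral measure is $\mu$. For $\mu=\mu_n$, its spatial average is
\[\overline F=\frac1{E_n}\int_{[0,\sqrt{E_n}]^2}F(f(y+\cdot))\,dy .\]

\subsection{An averaging inequality}

We need a sampling inequality of Marcinkiewicz--Zygmund type. If $C_1$ is a large absolute constant, $\mu$ is $C_1M$-regular and $P$ is a trigonometric polynomial of degree at most $2M$, then
\begin{equation}\label{eq:MZ}
\tfrac14\int|P|^2d\sigma\le\int|P|^2d\mu\le3\int|P|^2d\sigma .
\end{equation}
Indeed, convolving $\mu$ with the uniform law on an arc of length $1/(C_1M)$ gives a density between $\frac12$ and $2$. It changes the integral by at most $C(C_1M)^{-1}\int|(|P|^2)'|\,d\sigma$, which is at most $CC_1^{-1}\int|P|^2d\sigma$ by Bernstein's inequality.

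\begin{lemma}\label{lem:avg}
If $\mu_n$ is $C_1M$-regular then, with $\rho=CM/\Nc$,
\[\|\overline F[2]\|^2\le\rho\|F\|_{\mu_n}^2,\qquad\|\overline F[\ge4]\|^2\le3\rho^2\|F\|_{\mu_n}^2,\qquad\|\overline F[\ge6]\|^2\le\rho^6S_6(n)\|F\|_{\mu_n}^2 .\]
\end{lemma}

\begin{proof}
Let $V\subset\ell^2(\Lambda_n)$ be spanned by the functions $e^{im\theta_\lambda}$, $|m|\le M$. By \eqref{eq:MZ} and Cauchy--Schwarz,
\begin{equation}\label{eq:point}
|g(\lambda)|^2\le\rho\sum_{\lambda'}|g(\lambda')|^2\qquad(g\in V,\ \lambda\in\Lambda_n).
\end{equation}
Write $F[q]$ in terms of Wick products, as $\sum G(\lambda_1,\dots,\lambda_q):\!a_{\lambda_1}\cdots a_{\lambda_q}\!:$ with $G$ symmetric. Then $\|F[q]\|^2=q!\sum|G|^2$. Since $F$ is a function of $\xi^M$, we have $G\in V^{\otimes q}$, so \eqref{eq:point} applies in each variable. Averaging over translations multiplies $G$ by the indicator of $\lambda_1+\dots+\lambda_q=0$.

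For $q=2$, \eqref{eq:point} gives $\sum_\lambda|G(\lambda,-\lambda)|^2\le\rho\sum|G|^2$.

For $q\ge4$, fix $\lambda_5,\dots,\lambda_q$. It suffices to show, for $G\in V^{\otimes4}$ and any $w\in\Z^2$, that
\[\sum_{\lambda_1+\dots+\lambda_4=w}|G|^2\le3\rho^2\sum|G|^2 .\]
If $\lambda_1+\lambda_2\ne w$, there are at most two choices of $(\lambda_3,\lambda_4)$. Applying \eqref{eq:point} in the last two variables bounds these terms by $2\rho^2\sum|G|^2$. In the remaining terms $\lambda_2=w-\lambda_1$ and $\lambda_4=-\lambda_3$. Applying \eqref{eq:point} in the second and fourth variables bounds them by $\rho^2\sum|G|^2$.

For $q\ge6$, fix $\lambda_7,\dots,\lambda_q$ and apply \eqref{eq:point} in the first six variables. The number of sextuples with a given sum is a Fourier coefficient of $|\sum_\lambda e^{2\pi i\langle\lambda,x\rangle}|^6$, so it is at most $S_6(n)$. Summing over $q$ completes the proof.
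\end{proof}

\subsection{The second and fourth chaoses}

For a finite measure $\mu$ invariant under rotation by $\pi$, the law of $\xi^M$ depends only on
\[z=\big(\widehat\mu(0)-1,\widehat\mu(2),\dots,\widehat\mu(2M)\big)\in\R\times\mathbb C^M .\]
Its covariance is $I+A(z)$, where $A$ is linear and $\|A(z)\|_{HS}\le C\sqrt M|z|$. Let $c_F(z)$ be the mean of $F$ under this Gaussian law. For $|z|\le c_0M^{-1/2}$ we claim that
\begin{equation}\label{eq:cauchy}
\|Dc_F(z)\|\le C\sqrt M\,\|F\|_\sigma,\qquad\|D^2c_F(z)\|\le CM\|F\|_\sigma .
\end{equation}
To see this, let $\ell_A$ be the density of $N(0,I+A)$ with respect to $N(0,I)$. It extends holomorphically to complex symmetric $A$ with $\|A\|_{HS}<1/4$, and a Gaussian integral gives $\|\ell_A\|_\sigma^2=\det(I-A\overline A)^{-1/2}\le C$. So $A\mapsto\E_\sigma[F\ell_A]$ is holomorphic and bounded by $C\|F\|_\sigma$ on that ball. Cauchy's estimates give \eqref{eq:cauchy}.

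A rotation by $\vartheta$ multiplies $z_k$ by $e^{\pm2ik\vartheta}$ and preserves $c_F$. The Taylor expansion at $0$ therefore has the form
\begin{equation}\label{eq:taylor}
c_F(z)=c_F(0)+\gamma_Fz_0+\sum_{k=0}^M\kappa_{F,k}|z_k|^2+O_F(|z|^3).
\end{equation}
This defines $\gamma_F$ and $\kappa_F$, which are linear in $F$.

\begin{proposition}\label{prop:F}
{\rm(i)} If $\mu_n$ is $C_1M$-regular, then
\[\big\|\overline F[2]-\gamma_F\sqrt{2/\Nc}\,W_0\big\|\le C\sqrt{M/\Nc}\,\min\{1,\sqrt M\,d_n(M)\}\,\big(\|F\|_{\mu_n}+\|F\|_\sigma\big).\]
{\rm(ii)} If $F$ is fixed and $\mu_n\Rightarrow\sigma$, then $\frac\Nc2\overline F[4]\simeq Q(\kappa_F)$ and $\|\overline F[\ge6]\|=o(1/\Nc)$.

{\rm(iii)} $|\gamma_F|\le C\sqrt M\|F\|_\sigma$ and $|\kappa_F|\le CM\|F\|_\sigma$.
\end{proposition}

\begin{proof}
Put $L_\lambda=\frac12|a_\lambda|^4-2|a_\lambda|^2+1$. In this proof $\lambda,\lambda'$ range over $\Lambda_n^+$. The $\zeta_\lambda$ form an orthonormal basis of the translation-invariant part of the second chaos. Every quadruple of lattice points with sum zero consists of two antipodal pairs. Hence the $L_\lambda$, together with the products $\zeta_\lambda\zeta_{\lambda'}$ over unordered pairs $\lambda\ne\lambda'$, form an orthonormal basis of the invariant part of the fourth chaos.

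Change the variance of each $a_\lambda$ to $1+s_\lambda$. The new law has density $\prod_\lambda(1+s_\lambda\zeta_\lambda+s_\lambda^2L_\lambda+\cdots)$, and the field remains stationary. So the mean of $\overline F$ becomes
\[c_F\Big(z^{(n)}+\frac2\Nc\sum_\lambda s_\lambda v_\lambda\Big),\qquad v_\lambda=(e^{-2ik\theta_\lambda})_{0\le k\le M},\]
where $z^{(n)}$ corresponds to $\mu_n$ and $|z^{(n)}|=d_n(M)$. Assume that $d_n(M)<c_0M^{-1/2}$. Comparing Taylor coefficients in $s$, and writing $W=(W_0,\dots,W_M)$ and $\mathcal H=D^2c_F(z^{(n)})$, we get
\begin{align}
\overline F[2]&=\sqrt{2/\Nc}\;Dc_F(z^{(n)})[W],\label{eq:two}\\
\overline F[4]&=\frac2{\Nc^2}\Big(\sum_{\lambda\ne\lambda'}\mathcal H[v_\lambda,v_{\lambda'}]\zeta_\lambda\zeta_{\lambda'}+\sum_\lambda\mathcal H[v_\lambda,v_\lambda]L_\lambda\Big).\label{eq:four}
\end{align}

For a real linear form $\ell$, the variance of $\ell[W]$ is the $\mu_n$-mean square of a trigonometric polynomial of degree $2M$. By \eqref{eq:MZ} it is at most $C\|\ell\|^2$. Take $\ell=Dc_F(z^{(n)})-Dc_F(0)$, whose norm is at most $CMd_n(M)\|F\|_\sigma$ by \eqref{eq:cauchy}. Then \eqref{eq:two} gives (i). If instead $d_n(M)\ge c_0M^{-1/2}$, (i) follows from Lemma \ref{lem:avg} and the bound on $\gamma_F$ contained in \eqref{eq:cauchy}.

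For fixed $F$, the right side of \eqref{eq:four} differs from $\Nc^{-1}(\mathcal H[W,W]-\E\mathcal H[W,W])$ by a sum of $\Nc/2$ independent centred terms of size $O(\Nc^{-2})$. Also $\mathcal H\to D^2c_F(0)$, and $D^2c_F(0)[W,W]=2\sum_k\kappa_{F,k}|W_k|^2$. This proves the first half of (ii). The second half follows from Lemma \ref{lem:avg}, since $\rho^6S_6(n)=O_M(\Nc^{-5/2})$.

Finally, $\|F\|_{\mu_n}\to\|F\|_\sigma$ because $F$ is bounded and the laws of $\xi^M$ converge in total variation. Hence (ii) and Lemma \ref{lem:avg} give $|\kappa_F|=\lim\frac\Nc2\|\overline F[4]\|\le CM\|F\|_\sigma$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Localization}

We use a smoothed form of the integral-geometric localization of \cite{NS16}. An \emph{oval} of a smooth function $g$ is a component of $\{g=u\}$ which is a closed curve, on which $\nabla g\ne0$, and which has $g>u$ on its inner side. Below, $r$ and $M$ denote powers of $2$.

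Let $\chi$ equal $1$ on $[0,\frac12]$, vanish on $[1,\infty)$, and be linear in between. Put $\chi_1=\chi$, and $\chi_r(t)=\chi(t/r)-\chi(2t/r)$ for $r\ge2$. Define
\[\varphi_r(g)=\sum_{\Gamma\text{ oval of }g}\chi_r(\diam\Gamma)\,\frac{(r-\dist(0,\Gamma))_+}{\int_{\R^2}(r-\dist(y,\Gamma))_+\,dy}.\]
This functional is rotation invariant. Each summand is at most $r^{-2}$, vanishes unless $\Gamma\subset\bar B(0,2r)$, and is Lipschitz in $\Gamma$ for the Hausdorff distance, with an absolute constant. By Lemma \ref{lem:local}(ii), each moment of $\varphi_r(f)$ is bounded uniformly in $r$ and $\mu$.

Let $f^M$ be the part $|m|\le M$ of the Bessel series of $f$. For $M\ge64$ put
\[\Psi_M=\sum_{r\le M/64}\min\{\varphi_r(f^M),M\},\qquad\Delta_M=\Psi_M-\Psi_{M/2},\qquad\Psi_{32}=0 .\]
These are bounded rotation invariant functions of $\xi^M$.

\begin{lemma}\label{lem:loc}
Let $1<b<2-\alpha_u$. If $\mu$ is $M$-regular, then $\|\Delta_M\|_\mu\le CM^{-b}$. If $\mu_n$ is $M$-regular and $M\le\Nc$, then $\|\Kc_n^u/E_n-\overline{\Psi_M}\|\le CM^{-b}$.
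\end{lemma}

\begin{proof}
We may assume $M$ large. We have $|J_m(s)|\le(es/2|m|)^{|m|}$, and the derivatives of $J_m(s)e^{im\vartheta}$ are combinations of the neighbouring modes. Together with Lemma \ref{lem:local}(i), this shows that outside an event of probability $Ce^{-cM}$ the following hold in $B(0,M/10)$: the $C^1$ distance from $f$ to $f^M$ is at most $e^{-M}$, and $f$ has no $e^{-M/3}$-critical point.

Let $r\le M/64$. On that event, Lemma \ref{lem:iso} matches each oval of either function in $\bar B(0,2r)$ with an oval of the other, within distance $2e^{-2M/3}$. So $|\varphi_r(f)-\varphi_r(f^M)|$ is at most $Ce^{-2M/3}$ times the number of level curves meeting $B(0,3r)$. The moment bounds control the exceptional event and the truncation at $M$. We obtain
\begin{equation}\label{eq:approx}
\Big\|\Psi_M-\sum_{r\le M/64}\varphi_r(f)\Big\|_\mu\le CM^{-9}.
\end{equation}

Put $R=M/64$. The ovals contributing to $\varphi_R$ meet $B(0,R)$ and have diameter at least $R/4$. Hence $\varphi_R(f)$ is at most $R^{-2}$ times a sum of $O(1)$ variables $X(y,R/1000)$. Theorem \ref{thm:cross} and \eqref{eq:approx} give the first assertion.

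On the torus, unfolding the integral shows that $E_n\sum_{r\le R}\overline{\varphi_r}$ counts the ovals of $f$ modulo periods, with weights $\chi(\diam\Gamma/R)$. These ovals correspond bijectively, as outer boundaries, to the components of $\{T_n>u\}$ with bounded lifts. Any other component either has a non-contractible boundary curve, or has a union of disjoint discs as its complement; there is at most one of the latter kind. Therefore
\begin{equation}\label{eq:rem}
0\le\Kc_n^u-E_n\sum_{r\le R}\overline{\varphi_r}\le1+Y,
\end{equation}
where $Y$ counts the level curves on the rescaled torus whose lifts have diameter at least $R/2$. Each such curve has a lift counted by $X(y,R/1000)$, for a set of $y$ in the period square of area at least $cR^2$. So $Y\le CR^{-2}\int X(y,R/1000)\,dy$, the integral being over that square, and Theorem \ref{thm:cross} gives $\|Y\|\le CE_nM^{-b}$. As $M\le\Nc=n^{o(1)}$, the term $1$ in \eqref{eq:rem} is negligible.
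\end{proof}

By Lemma \ref{lem:loc} for $\sigma$ and Proposition \ref{prop:F}(iii),
\begin{equation}\label{eq:coef}
|\gamma_{\Delta_M}|\le CM^{1/2-b},\qquad|\kappa_{\Delta_M}|\le CM^{1-b}.
\end{equation}
Since $b>1$, we may define
\begin{equation}\label{eq:def}
\gamma(u)=\lim_{M\to\infty}\gamma_{\Psi_M},\qquad\kappa(u)=\lim_{M\to\infty}\kappa_{\Psi_M}\quad\text{in }\ell^2 .
\end{equation}
For $u=0$, multiplying $f$ by a positive constant does not change $\Psi_M$. So $c_{\Psi_M}(z_0,0,\dots,0)$ is constant, and $\gamma(0)=\kappa_0(0)=0$.

\subsection{Summation over scales}

\begin{proposition}\label{prop:master}
Let $1<b<2-\alpha_u$. Suppose that $\mu_n\Rightarrow\sigma$ and that $\mu_n$ is $R_n$-regular, where $R_n\le\Nc$ and $\Nc R_n^{-b}\to0$. Then
\begin{equation}\label{eq:high}
\frac{\Nc}{2E_n}\Kc_n^u[4]\simeq Q(\kappa(u)),\qquad\|\Kc_n^u[\ge6]\|=o(E_n/\Nc),
\end{equation}
and
\begin{equation}\label{eq:low}
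\Big\|\frac{\Kc_n^u[2]}{E_n}-\gamma(u)\sqrt{\frac2\Nc}\,W_0\Big\|\le\frac{C\,\Sigma_n}{\sqrt\Nc}+o\Big(\frac1\Nc\Big),
\end{equation}
where
\[\Sigma_n=\sum_{M\le\Nc}M^{1/2-b}\min\{1,\sqrt M\,d_n(M)\}\qquad(M\text{ dyadic}).\]
\end{proposition}

\begin{proof}
Let $M_n$ be the largest power of $2$ not exceeding $R_n/C_1$. By Lemma \ref{lem:loc},
\[\Kc_n^u/E_n=\sum_{M\le M_n}\overline{\Delta_M}+o(1/\Nc)\quad\text{in }L^2 .\]
For fixed $M_0$, Lemmas \ref{lem:avg} and \ref{lem:loc} give
\[\sum_{M_0<M\le M_n}\big\|\overline{\Delta_M}[\ge4]\big\|\le\frac C\Nc\sum_{M>M_0}M^{1-b}\le\frac{CM_0^{1-b}}\Nc .\]
The terms with $M\le M_0$ add up to $\overline{\Psi_{M_0}}$, to which Proposition \ref{prop:F}(ii) applies. Let $n\to\infty$ and then $M_0\to\infty$. By \eqref{eq:def} this proves \eqref{eq:high}.

For \eqref{eq:low}, sum Proposition \ref{prop:F}(i) over $F=\Delta_M$, $M\le M_n$. By \eqref{eq:coef}, replacing $\gamma_{\Psi_{M_n}}$ with $\gamma(u)$ costs at most $C\Nc^{-1/2}M_n^{1/2-b}\le CM_n^{-b}=o(1/\Nc)$.
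\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nodal}]
Take $R_n=\Nc^{9/10}$ and $b<7/6$ close to $7/6$, so that $9b/10>1$. Since $\Dc_n=2\Kc_n^0$ and the odd projections vanish, (i) is \eqref{eq:high}.

Assume (B). For $M\le\Nc^{7/9}$ we have $d_n(M)\le M^{1/8}o(\Nc^{-1/2})$, uniformly in $M$. Hence
\[\Sigma_n\le o(\Nc^{-1/2})\sum_MM^{9/8-b}+C\Nc^{-\frac79(b-\frac12)}=o(\Nc^{-1/2}),\]
because $\frac98<\frac76$ and $\frac79\cdot\frac23>\frac12$. As $\gamma(0)=0$, \eqref{eq:low} gives (ii). The same argument proves \eqref{eq:main} at every level under (A) and (B).

Along $S'$ we have $\sqrt M\,d_n(M)\le M\Nc^{-1/2+o(1)}$. Splitting the sum at $M=\sqrt\Nc$ gives $\Sigma_n\le\Nc^{1/4-b/2+o(1)}$. Thus $\Var(\Dc_n[2])\le n^2\Nc^{-1/2-b+o(1)}$, and (iii) follows on letting $b\uparrow7/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
We may assume $\eps<1/2$. Put $\delta=\Nc^{-1/2-\eps}$, so that $\mu_n$ is $c/\delta$-regular. Choose $b<2$ so close to $2$ that $\delta^b=o(1/\Nc)$ and $\delta^{\frac23(b-\frac12)}=o(\Nc^{-1/2})$. Using $d_n(M)\le CM\delta$ and splitting the sum at $M=\delta^{-2/3}$, we get
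\[\Sigma_n\le C\delta^{\frac23(b-\frac12)}=o(\Nc^{-1/2}).\]
Now \eqref{eq:main} follows from Proposition \ref{prop:master}.

For \eqref{eq:odd}, let $\mathcal X_n$ be the Euler characteristic of $\{T_n\ge u\}$. By the Gauss--Bonnet theorem, it is the number of contractible level curves with $T_n>u$ on the inner side, minus the number with $T_n<u$ on the inner side. Recall that $-T_n$ is a translate of $T_n$. The argument leading to \eqref{eq:rem} and the bound on $Y$ then give
\[\mathcal X_n=\Kc_n^u-\Kc_n^{-u}+o(E_n/\Nc)\quad\text{in }L^2 .\]
When the variances of the $a_\lambda$ are perturbed, the rescaled field has variance $s=1+z_0$, and the covariance matrix of its gradient has determinant $(s^2-|z_1|^2)/4$. The Gaussian kinematic formula \cite{AT} shows that the mean of $\mathcal X_n/E_n$ is
\[\frac1{4\pi}\sqrt{1-\frac{|z_1|^2}{s^2}}\;\frac u{\sqrt s}\,\phi\Big(\frac u{\sqrt s}\Big).\]
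The derivation of \eqref{eq:four} used only translation invariance, square integrability and the smooth dependence of the mean on $z$, so it applies to $\mathcal X_n/E_n$. The coefficient of $|z_1|^2$ in the last display at $z=0$ is $-u\phi(u)/8\pi$. Comparing fourth chaoses by means of \eqref{eq:high} proves \eqref{eq:odd}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:corr}]
If $Y_n\simeq Q(\kappa)$, then $\E[Y_nW_0]\to\E[Q(\kappa)Z_0]=0$. So the residual of $Y_n$ after regression on $W_0$ is also $\simeq Q(\kappa)$. Apply this to \eqref{eq:main} and to the normalized nodal length.
\end{proof}

\appendix
\section{Proofs of auxiliary lemmas}\label{app}

The following stability statement is standard; compare \cite{NS09}.

\begin{lemma}\label{lem:iso}
Suppose that $g_0$ has no $\beta$-critical point in a disc $U$, and that $|g_1-g_0|$ and $|\nabla g_1-\nabla g_0|$ are at most $\eta\le\beta/2$ on $U$. Then there is an isotopy between $\{g_0=u\}$ and $\{g_1=u\}$, defined in both directions at all points farther than $2\eta/\beta$ from $\partial U$. It moves points by at most $2\eta/\beta$ and takes ovals to ovals.
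\end{lemma}

\begin{proof}
Let $g_s=g_0+s(g_1-g_0)$. On $\{g_s=u\}$ we have $|\nabla g_s|\ge\beta/2$. The vector field $-(g_1-g_0)\nabla g_s/|\nabla g_s|^2$ transports these level sets, and has norm at most $2\eta/\beta$ on them. The side on which $g_s>u$ varies continuously with $s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
(i) All partial derivatives of $f$ have variance at most $1$. By Sobolev embedding and Gaussian concentration, $\|f\|_{C^2(3q)}\le H=C\sqrt{\log(1/\beta)}$ outside an event of probability $\beta$. In that case, a $\beta$-critical point in $q$ is the centre of a disc of radius $c\beta/H$ consisting of $3\beta$-critical points. The vector $(f,\nabla f)$ at a point has covariance $\operatorname{diag}(1,\frac12,\frac12)$, so the expected area of the $3\beta$-critical points in $3q$ is $O(\beta^3)$. Markov's inequality gives the bound $C\beta H^2$.

(ii) By stationarity we may take $q\subset B(0,1)$. Let $P$ be the Taylor polynomial of $f$ at $0$ of degree $m$. Its $C^1$ distance to $f$ on $B(0,3)$ has expectation $O(e^{-2m})$. So, outside an event of probability $Ce^{-cm}$, this distance is at most $e^{-m}$ and $f$ has no $e^{-m/3}$-critical point in $B(0,3)$. By Lemma \ref{lem:iso}, for large $m$, distinct level curves meeting $q$ then give distinct components of $\{P=u\}\cap\bar B(0,2)$. There are $O(m^2)$ of these, by the Milnor--Thom bound.

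(iii) Write $h(y)=\int g(\theta)e^{i\langle y,\theta\rangle}d\mu(\theta)$ with $\|g\|_{L^2(\mu)}\le t$, and centre the disc at $0$. Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $B(0,6)$ and Fourier transform supported in $B(0,1)$. Put $H(y)=\psi(y/r)h(y)$. Its Fourier transform is supported within $1/r$ of the unit circle, and
\[|\widehat H(w)|^2\le Cr^4\mu(B(w,1/r))\int_{B(w,1/r)}|g|^2d\mu\le Cr^3\int_{B(w,1/r)}|g|^2d\mu .\]
Hence $\int|H|^2\le Crt^2$. The Stein--Tomas theorem \cite{Ste} states, for this Fourier support, that $\|H\|_{L^6}\le Cr^{-1/2}\|H\|_{L^2}$; so $\|H\|_{L^6}\le Ct$. Since the spectrum of $H$ is bounded, $\sum_q\sup_q|H|^p\le C\int|H|^p$ for $p=2,6$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arith}]
(i) We use three published results.
\begin{itemize}
\item Erd\H os and Hall \cite{EH99}: for almost all $n\in S$, $\delta_n\le(\log n)^{-\frac12\log(\pi/2)+o(1)}$. Since $\Nc=(\log n)^{\frac12\log2+o(1)}$ for almost all $n\in S$, this gives $\delta_n\le\Nc^{-3/5}$.
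\item Kubilius \cite{Kub}: the number of Gaussian prime ideals of norm at most $x$ with argument in an interval $I\subset[0,\pi/2)$ is $\frac2\pi|I|\operatorname{Li}(x)+O(xe^{-c\sqrt{\log x}})$, uniformly in $I$.
\item Erd\H os and Hall \cite{EH76}: take $\omega\ge(1+\eps)\log_2G$ independent uniform elements of an abelian group of order $G\to\infty$. With probability tending to one, every element of the group is a subset sum in $(1+o(1))2^\omega/G$ ways.
\end{itemize}

Choose $n$ uniformly from $S\cap[1,N]$, a set of size $\asymp N/\sqrt{\log N}$. Put $y=\exp((\log\log N)^3)$, and divide $(y,\infty)$ into consecutive intervals of ratio $1+1/\log N$. Write $n=n'p_1\cdots p_\omega$, where the $p_j$ are the prime factors exceeding $y$ that are $\equiv1\pmod4$, listed with multiplicity. By the usual normal order estimates, with probability $1-o(1)$ we have $\omega\sim\frac12\log\log N$ and $\Nc_{n'}=2^{o(\omega)}$.

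Only $O(N/\log N)$ integers up to $N$ have two prime factors in one of the intervals, so we discard them. Group the remaining $n$ according to $n'$ and the set of occupied intervals. The groups not entirely contained in $[1,N]$ cover $O(N\log\log N/\log N)$ integers up to $N$, and we discard them too.

Within a group the $p_j$ are independent, each uniform among the primes $\equiv1\pmod4$ of its interval. Let $\vartheta_j$ be the argument, modulo $\pi/2$, of one of the two prime ideals above $p_j$, chosen by a fair coin. Apply Kubilius' theorem to sectors of angle about $1/\log N$; the relative error is smaller than any power of $1/\log N$. So the $\vartheta_j$ can be coupled with independent uniform angles in such a way that, with probability $1-o(1)$, each differs from its partner by $O(1/\log N)$.

By unique factorization,
\[\mu_n=\mu_{n'}*\nu_1*\dots*\nu_\omega,\qquad\nu_j=\tfrac12(\delta_{\vartheta_j}+\delta_{-\vartheta_j}),\]
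and $\Nc=2^{\omega(1+o(1))}\le(\log N)^{0.35}$. Modulo $\pi/2$, the convolution of the $\nu_j$ is a translate of the law of the subset sums of the $2\vartheta_j$. Round the doubled uniform angles down to multiples of $\pi/2G$, with $G=\lfloor2^{0.95\omega}\rfloor$. The total displacement of any subset sum is $O(\omega/G)=o(\Nc^{-9/10})$. By \cite{EH76}, with probability $1-o(1)$ every arc $I$ of length at least $\Nc^{-9/10}$ has $\mu_n(I)=(1+o(1))\sigma(I)$. This gives (A).

Finally, $\widehat\mu_n(m)=0$ unless $4\mid m$, and $|\widehat\mu_n(4k)|\le\prod_j|\cos4k\vartheta_j|$. For independent uniform angles this product has mean square $2^{-\omega}$. For $k\le2\Nc$ the coupling changes it by $O(\Nc\omega/\log N)=o(\Nc^{-1/2})$. Markov's inequality over the $O(\omega)$ dyadic values of $M$ gives $d_n(M)^2\le C\omega^2M2^{-\omega}$ for all $M\le\Nc$, with probability $1-o(1)$.

(ii) Let $p=\varpi\overline\varpi$ and $\vartheta=4\arg(\varpi)/\pi$, and write $\langle\!\langle t\rangle\!\rangle$ for the distance from $t$ to $\Z$. The number $\vartheta$ is irrational. By Baker's theorem on linear forms in logarithms \cite{Bak},
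\[\tau=\limsup_{q\to\infty}\frac{\log(1/\langle\!\langle q\vartheta\rangle\!\rangle)}{\log q}\]
is finite; also $\tau\ge1$. Take a sequence of continued fraction denominators $q$ with $\langle\!\langle q\vartheta\rangle\!\rangle=q^{-\tau+o(1)}$, and let $n=p^{q-1}$. Then $\Nc=4q$. In units of $\pi/2$, the angles of $\Lambda_n$ are a translate of the points $l\vartheta$ modulo $1$, $0\le l<q$. These lie within $1/q$ of $q$ equally spaced points, so $\delta_n=O(1/q)$ and (A) holds. Moreover
\[|\widehat\mu_n(4j)|=\frac{|\sin\pi jq\vartheta|}{q|\sin\pi j\vartheta|}\le\frac{Cj\,\langle\!\langle q\vartheta\rangle\!\rangle}{q\,\langle\!\langle j\vartheta\rangle\!\rangle}.\]
The points $j\vartheta$, $|j|\le J$, are $J^{-\tau-o(1)}$-separated modulo $1$, so $\sum_{1\le j\le J}\langle\!\langle j\vartheta\rangle\!\rangle^{-2}\le J^{2\tau+o(1)}$. With $J=\Nc^{7/9}$, the sum in (B) is at most
\[J^{7/4+2\tau}q^{-2-2\tau+o(1)}=q^{-\frac{23}{36}-\frac49\tau+o(1)}\le q^{-13/12+o(1)}=o(1/\Nc).\qedhere\]
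\end{proof}

\begin{thebibliography}{CMMR}
\bibitem[AT]{AT} R. J. Adler, J. E. Taylor, \emph{Random Fields and Geometry}, Springer, 2007.
\bibitem[Bak]{Bak} A. Baker, \emph{Transcendental Number Theory}, Cambridge Univ. Press, 1975.
\bibitem[BMM22]{BMM22} D. Beliaev, M. McAuley, S. Muirhead, Fluctuations of the number of excursion sets of planar Gaussian fields, \emph{Probab. Math. Phys.} 3 (2022).
\bibitem[BMM24]{BMM24} D. Beliaev, M. McAuley, S. Muirhead, A central limit theorem for the number of excursion set components of Gaussian fields, \emph{Ann. Probab.} 52 (2024).
\bibitem[BMM25]{BMM25} D. Beliaev, M. McAuley, S. Muirhead, A covariance formula for the number of excursion set components of Gaussian fields and applications, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 61 (2025).
\bibitem[BS]{BS} E. Bogomolny, C. Schmit, Percolation model for nodal domains of chaotic wave functions, \emph{Phys. Rev. Lett.} 88 (2002).
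\bibitem[BB]{BB} E. Bombieri, J. Bourgain, A problem on sums of two squares, \emph{Int. Math. Res. Not.} (2015).
\bibitem[Bor]{Bor} C. Borell, The Brunn--Minkowski inequality in Gauss space, \emph{Invent. Math.} 30 (1975).
\bibitem[Bou]{Bou} J. Bourgain, On toral eigenfunctions and the random wave model, \emph{Israel J. Math.} 201 (2014).
\bibitem[CMMR]{CMMR} V. Cammarota, R. W. Maffucci, D. Marinucci, M. Rossi, Correlation structure and resonant pairs for arithmetic random waves, arXiv preprint (2023).
\bibitem[CMR]{CMR} V. Cammarota, D. Marinucci, M. Rossi, Lipschitz--Killing curvatures for arithmetic random waves, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 24 (2023).
\bibitem[EH76]{EH76} P. Erd\H os, R. R. Hall, Probabilistic methods in group theory II, \emph{Houston J. Math.} 2 (1976).
\bibitem[EH99]{EH99} P. Erd\H os, R. R. Hall, On the angular distribution of Gaussian integers with fixed norm, \emph{Discrete Math.} 200 (1999).
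\bibitem[KKW]{KKW} M. Krishnapur, P. Kurlberg, I. Wigman, Nodal length fluctuations for arithmetic random waves, \emph{Ann. of Math.} 177 (2013).
\bibitem[Kub]{Kub} J. Kubilius, The distribution of Gaussian primes in sectors and contours, \emph{Leningrad. Gos. Univ. U\v c. Zap. Ser. Mat. Nauk} 137 (1950).
\bibitem[KW]{KW} P. Kurlberg, I. Wigman, Variation of the Nazarov--Sodin constant for random plane waves and arithmetic random waves, \emph{Adv. Math.} 330 (2018).
\bibitem[MPRW]{MPRW} D. Marinucci, G. Peccati, M. Rossi, I. Wigman, Non-universality of nodal length distribution for arithmetic random waves, \emph{Geom. Funct. Anal.} 26 (2016).
\bibitem[McA]{McA} M. McAuley, Limit theorems for non-local functionals of smooth Gaussian fields via quasi-association, arXiv:2601.04002.
\bibitem[MM]{MM} M. McAuley, S. Muirhead, Limit theorems for the number of sign and level-set clusters of the Gaussian free field, arXiv preprint (2025).
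\bibitem[MRV]{MRV} S. Muirhead, A. Rivera, H. Vanneuville, The phase transition for planar Gaussian percolation models without FKG, \emph{Ann. Probab.} 51 (2023).
\bibitem[NS09]{NS09} F. Nazarov, M. Sodin, On the number of nodal domains of random spherical harmonics, \emph{Amer. J. Math.} 131 (2009).
\bibitem[NS16]{NS16} F. Nazarov, M. Sodin, Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions, \emph{J. Math. Phys. Anal. Geom.} 12 (2016).
\bibitem[NS20]{NS20} F. Nazarov, M. Sodin, Fluctuations in the number of nodal domains, \emph{J. Math. Phys.} 61 (2020).
\bibitem[Roz]{Roz} Y. Rozenshein, The number of nodal components of arithmetic random waves, \emph{Int. Math. Res. Not.} (2017).
\bibitem[Ste]{Ste} E. M. Stein, \emph{Harmonic Analysis}, Princeton Univ. Press, 1993.
\bibitem[XZ]{XZ} G. Xie, C. Zhang, Sharp bounds for toral eigenfunctions and threefold additive energy on circles, arXiv:2610.37423.
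\bibitem[Zyg]{Zyg} A. Zygmund, On Fourier coefficients and transforms of functions of two variables, \emph{Studia Math.} 50 (1974).
\end{thebibliography}
\end{document}
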